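# Multiplicity one for Arthur packets of real symplectic and orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Arthur packet of $\mathrm{Sp}(2n,\mathbb R)$ and of $\mathrm{SO}(p,q)$ is multiplicity free. This settles the problem left open by Mœglin and Renard. It follows that, over any number field, the discrete automorphic spectra of $\mathrm{Sp}_{2n}$, of $\mathrm{Mp}_{2n}$ and of every orthogonal group $\mathrm O(V)$ are multiplicity free. The proof first induces the packet to a larger group, chosen so that the nilpotent orbit controlling the relevant translation functor has normal closure.

## 1. Introduction

Let $V$ be a real symplectic or quadratic space, and let $G=\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. To an Arthur parameter $\psi:W_{\mathbb R}\times \mathrm{SL}_2(\mathbb C)\to{}^LG$ is attached a unitary representation of finite length
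$$\pi^A(\psi)=\bigoplus_\pi \pi\boxtimes\rho_\pi$$
of $G\times A(\psi)$, where $A(\psi)$ is the component group of the centralizer of $\psi$. It is characterized by endoscopic character identities. Its existence is due to Arthur [Ar] for quasi-split $G$, and to Mœglin and Renard [MR1–MR4] in general. We call
$$\Pi(\psi)=\sum_\pi(\dim\rho_\pi)\,[\pi]$$
the Arthur packet. As in [Ar], when $G$ is even orthogonal, $[\pi]$ is the class of $\pi$ up to conjugation by $\mathrm O(V)$.

The multiplicity one problem asks whether $\dim\rho_\pi\le1$ always holds. These dimensions enter Arthur's formula for automorphic multiplicities.

### Previous results

Multiplicity one was proved by Mœglin over $p$-adic fields [M1]. Mœglin and Renard proved it over $\mathbb C$ [MR5] and for real unitary groups [MR4]. For real symplectic and orthogonal groups, the main known non-tempered cases were:

* parameters with regular integral infinitesimal character [AMR];
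* unipotent parameters [M3, MR3];
* "very regular" parameters, in which the discrete series parameters are far from each other and from the unipotent part [MR2].

In [MR1], Mœglin and Renard obtain every packet of good parity from a very regular one by a translation functor. They state multiplicity one as their goal, and explain that they do not reach it because the translation crosses walls. Adams, Ionov, Mason-Brown and Vogan [AIMV] have recently described the packets of all real reductive groups by induction from unipotent packets. That description also leaves the induced modules undecomposed. To my knowledge the problem has remained open.

### New results

**Theorem A.** *For $G=\mathrm{Sp}(2n,\mathbb R)$ or $\mathrm{SO}(p,q)$ and every Arthur parameter $\psi$, the packet $\Pi(\psi)$ is multiplicity free. Equivalently, every nonzero $\rho_\pi$ is a character of $A(\psi)$.*

We also prove this for the unbounded parameters that must be allowed in the absence of the Ramanujan conjecture (§7).

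The next theorem concerns the cohomologically induced modules in the Mœglin–Renard formula (2.2) below. Saturated parameters are defined in §5.

**Theorem B.** *For every $\psi$ of good parity, the modules $A_{\mathfrak q}(t,\sigma)$ in (2.2) are multiplicity free and pairwise disjoint. If $\psi$ is saturated, each is irreducible or zero.*

**Corollary C.** *Let $\pi$ belong to an Arthur packet of $G$, and let $\tau$ be any irreducible unitary representation of $\mathrm{GL}_k(\mathbb R)$. Then the parabolically induced representation $\tau\rtimes\pi$ is multiplicity free.*

**Theorem D.** *Over any number field, each irreducible representation occurs at most once in the discrete automorphic spectrum of each of the following groups:*

1. *$\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$;*
2. *the metaplectic group $\mathrm{Mp}_{2n}$;*
3. *the full orthogonal group $\mathrm O(V)$ of any nondegenerate quadratic space.*

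We use Arthur's classification [Ar] as a cited result. The statements it left pending are treated in [AGIKMS] and, for the weighted fundamental lemma, in the preprint [HD].

### The idea

Translation into the weakly fair range preserves irreducibility and inequivalence when a certain moment map is birational onto a normal variety [V2; KV, Ch. VIII]. This condition always holds in type A. It can fail in types B, C and D.

We avoid the failure by changing the group. The packet of $\psi\oplus\vartheta\oplus\vartheta^\vee$ is parabolically induced from that of $\psi$, and induction cannot remove a multiplicity. So we may enlarge $\psi$ until the Jordan blocks of its unipotent part have no gaps. The whole very regular packet is then annihilated by one ideal, which comes from a line bundle on a partial flag variety. The corresponding nilpotent orbit has only even parts in the symplectic case, and only odd parts in the orthogonal case. For these orbits both birationality and normality hold.

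## 2. Notation and the results we use

Let $\mathcal R(G)$ be the free abelian group on the classes $[\pi]$ of irreducible Harish-Chandra modules, with the above convention for even orthogonal groups. An element is *multiplicity free* if all its coefficients are $0$ or $1$. We write $\tau\rtimes\pi$ for normalized induction from a Levi subgroup $\mathrm{GL}_k\times G_0$. This defines an additive map $\tau\rtimes{}:\mathcal R(G_0)\to\mathcal R(G)$. The coordinates of an infinitesimal character are called its *entries*.

We view $\psi$ as a self-dual representation of $W_{\mathbb R}\times\mathrm{SL}_2(\mathbb C)$, bounded on $W_{\mathbb R}$. Any $k$-dimensional representation $\vartheta$ of this group that is bounded on $W_{\mathbb R}$ defines an irreducible unitary representation $\pi_\vartheta$ of $\mathrm{GL}_k(\mathbb R)$.

Let $R[a]$ be the $a$-dimensional irreducible representation of $\mathrm{SL}_2(\mathbb C)$. For $t\in\frac12\mathbb Z_{>0}$, let $\phi_t$ be the representation of $W_{\mathbb R}$ induced from the character $(z/\bar z)^t$ of $\mathbb C^\times$. Put $\delta=\frac12$ if $G$ is odd orthogonal, and $\delta=0$ otherwise.

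A parameter has *good parity* if it has the form
$$\psi=\bigoplus_{i=1}^v\phi_{t_i}\otimes R[a_i]\ \oplus\ \psi_u,\qquad \psi_u=\bigoplus_{j=1}^{\ell}\eta_j\otimes R[b_j],\tag{2.1}$$
where $\eta_j\in\{1,\mathrm{sgn}\}$, and all $t_i+\frac{a_i-1}2$ and $\frac{b_j-1}2$ lie in $\delta+\mathbb Z$. We order the terms so that $t_1\ge\dots\ge t_v\ge\frac12$ and $b_1\ge\dots\ge b_\ell$.

For a subalgebra $\mathfrak q$ of the complexified Lie algebra $\mathfrak g$, put
$$\mathrm{pro}_{\mathfrak q}^{\mathfrak g}(Z)=\mathrm{Hom}_{U(\mathfrak q)}(U(\mathfrak g),Z).$$
Let $K$ be the complexification of a maximal compact subgroup of $G$. We use five known facts about packets.

**(F1) Parabolic induction.** *If $\mathrm{GL}_k(\mathbb R)\times G_0$ is a Levi subgroup of $G$, $\psi_0$ is a parameter of $G_0$, and $\vartheta$ is bounded of dimension $k$, then*
$$\Pi(\vartheta\oplus\psi_0\oplus\vartheta^\vee)=\pi_\vartheta\rtimes\Pi(\psi_0).$$

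See [Ar, §§2.2, 2.4] and [MR3, §2.1]. Up to the Kottwitz sign, $\Pi(\psi)$ is the transfer of the stable character of $\psi$ from the endoscopic group attached to $s_\psi=\psi(1,-1)$. The element $s_\psi$ lies in the dual Levi subgroup, and both the stable characters and the transfer commute with parabolic induction.

**(F2) Bad parity** [MR2, MR4]. *Write $\psi=\vartheta\oplus\psi_0\oplus\vartheta^\vee$, where $\psi_0$ has good parity and no entry of $\pi_\vartheta$ lies in $\delta+\mathbb Z$. If $G$ has no corresponding Levi subgroup, then $\Pi(\psi)=0$. Otherwise $\pi_\vartheta\rtimes\pi$ is irreducible for every $\pi$ in $\Pi(\psi_0)$.*

**(F3) Good parity** [MR2; MR1, §4.5]. *For $\psi$ as in (2.1),*
$$\Pi(\psi)=\sum_{\mathfrak q}\ \sum_{\sigma}\ [A_{\mathfrak q}(t,\sigma)].\tag{2.2}$$

Here $\mathfrak q=\mathfrak l+\mathfrak u$ runs over $\theta$-stable parabolic subalgebras with Levi subgroup
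$$L=\prod_i\mathrm U(p_i,q_i)\times G_0,\qquad p_i+q_i=a_i,$$
one for each possible list of signatures. The representation $\sigma$ runs over the packet of $G_0$ attached to a twist of $\psi_u$ by a quadratic character. The weight $t$ is $(t_1^{a_1},\dots,t_v^{a_v},0,\dots,0)$, where exponents denote repetition.

The module $A_{\mathfrak q}(t,\sigma)$ is cohomologically induced. It is a derived Zuckerman module of the $(L\cap K)$-finite part of $\mathrm{pro}_{\mathfrak q}^{\mathfrak g}(Z)$, where
$$Z\simeq\mathbb C_{t+\rho(\mathfrak u)}\otimes\sigma\quad\text{as an $\mathfrak l$-module.}\tag{2.3}$$

**(F4) The very regular case and translation.** *Let $m_1\gg\dots\gg m_v\gg0$ be integers, and put $\mu=(m_1^{a_1},\dots,m_v^{a_v},0,\dots,0)$.*

1. *As $(\mathfrak q,\sigma)$ runs over the indices in (2.2), the modules $A_{\mathfrak q}(t+\mu,\sigma)$ are irreducible and have distinct classes in $\mathcal R(G)$.*
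2. *Let $F$ be the irreducible finite-dimensional representation of lowest weight $-\mu$, and let $\nu$ be the infinitesimal character of $\psi$. Then*
$$\bigl(A_{\mathfrak q}(t+\mu,\sigma)\otimes F\bigr)_\nu=A_{\mathfrak q}(t,\sigma).$$

The subscript denotes the summand of generalized infinitesimal character $\nu$. Part 1 is [MR2, 9.3], recalled in [MR1, §§2.3, 4.5]. It includes multiplicity one for unipotent packets [M3, MR3]. Part 2 is the theorem of [MR1, §4.5]. We need both only when $\psi_u\neq0$.

**(F5) Annihilators.** *The annihilator of each $\sigma$ in (2.2) is a maximal ideal of $U(\mathfrak g_0)$.*

For the packets of Adams, Barbasch and Vogan this is [ABV, Cor. 27.13]. Those packets agree with the ones used here by [AAM] for quasi-split groups, and by [AM] for their pure inner forms.

## 3. A translation theorem

The method of this section goes back to Bernstein and Vogan [V2; KV, Ch. VIII], and uses an observation of Borho and Brylinski [BB]. We need a version for all modules killed by a given ideal, so we give the proof.

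Let $\mathbf G$ be a connected complex reductive group and $K\subset\mathbf G$ a reductive subgroup, not necessarily connected. Let $P=MN$ be a standard parabolic subgroup, and put $X=P\backslash\mathbf G$. Fix a positive definite Weyl-invariant form on the real span of the weights. Consider the condition

$$\text{the moment map induces a surjection } S(\mathfrak g)\to\Gamma(T^*X,\mathcal O).\tag{S}$$

Let $z$ be a dominant real weight such that $z+\rho(\mathfrak n)$ is a character of $P$. Put
$$J(z)=\operatorname{Ann}_{U(\mathfrak g)}\mathrm{pro}_{\mathfrak p}^{\mathfrak g}(\mathbb C_{z+\rho(\mathfrak n)}),\qquad \nu=z+\rho(\mathfrak m).$$
The weight $\nu$ need not be dominant. Let $\mu$ be a dominant character of $P$, let $F$ be the irreducible representation of lowest weight $-\mu$, and put $T(Y)=(Y\otimes F)_\nu$.

**Proposition 3.1.** *Assume (S). Let $Y_1,Y_2$ be irreducible $(\mathfrak g,K)$-modules killed by $J(z+\mu)$. Then each $T(Y_i)$ is irreducible or zero. If $T(Y_1)\simeq T(Y_2)\ne0$, then $Y_1\simeq Y_2$.*

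*Proof.* **Step 1: homogeneous bundles.** For a finite-dimensional algebraic $P$-module $E$, let $\mathcal L(E)$ be the sheaf on $X$ of regular $E$-valued functions satisfying $f(pg)=p\cdot f(g)$. The algebra $U(\mathfrak g)$ acts by right differentiation.

Taylor expansion at $1$ embeds the stalk at the base point in $\mathrm{pro}_{\mathfrak p}^{\mathfrak g}(E)$, and every finite jet is attained. A differential operator on $X$ that kills this stalk is zero. Hence $\mathcal L(E)$ and $\mathrm{pro}_{\mathfrak p}^{\mathfrak g}(E)$ have the same annihilator. The latter module is the dual of $U(\mathfrak g)\otimes_{U(\mathfrak p)}E^*$. So if $E$ is irreducible of highest weight $\xi$, then $\mathcal L(E)$ has infinitesimal character $\xi+\rho(\mathfrak m)-\rho(\mathfrak n)$.

Put $\mathcal L=\mathcal L(\mathbb C_{z+\rho(\mathfrak n)})$ and $\mathcal L_+=\mathcal L(\mathbb C_{z+\mu+\rho(\mathfrak n)})$. The principal symbol of a global differential operator on $\mathcal L$ is a homogeneous function on $T^*X$. By (S) and induction on the order, *every global differential operator on $\mathcal L$ comes from $U(\mathfrak g)$.*

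**Step 2: separating $\mathcal L$.** The map $f\otimes w\mapsto(g\mapsto f(g)\otimes gw)$ is an $\mathcal O_X$-linear, $\mathfrak g$-equivariant isomorphism
$$\mathcal L_+\otimes F\simeq\mathcal L(\mathbb C_{z+\mu+\rho(\mathfrak n)}\otimes F).$$
Since $F/\mathfrak nF=\mathbb C_{-\mu}$, we get an $\mathcal O_X$-linear equivariant surjection
$$\beta:\mathcal L_+\otimes F\to\mathcal L.$$

Its kernel $\mathcal N$ has a finite filtration with quotients $\mathcal L(E)$, where $E$ is irreducible of highest weight $z+\rho(\mathfrak n)+\kappa$. Here $\kappa$ is $\mathfrak m$-dominant and is a nonzero sum of positive roots. Such a quotient has infinitesimal character $\nu+\kappa$, and
$$|\nu+\kappa|^2-|\nu|^2=|\kappa|^2+2\langle z,\kappa\rangle+2\langle\rho(\mathfrak m),\kappa\rangle>0.$$

Let $I_\nu$ be the maximal ideal of the center $Z(\mathfrak g)$ defined by $\nu$. We have shown that $\mathcal N$ is killed by an ideal $I'\subset Z(\mathfrak g)$ coprime to $I_\nu$. Choose $c\in I'$ with $c\equiv1\pmod{I_\nu}$.

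**Step 3: an identity of algebras.** The algebra
$$\mathcal A=\bigl(U(\mathfrak g)/J(z+\mu)\bigr)\otimes\operatorname{End}F$$
acts faithfully on $\mathcal L_+\otimes F$ by differential operators. Let $\Delta:U(\mathfrak g)\to\mathcal A$ be the diagonal homomorphism, and put $e=\Delta(c)$.

Then $e$ commutes with $\Delta(U(\mathfrak g))$, kills $\mathcal N$, and satisfies $\beta e=\beta$. It is therefore an idempotent with kernel $\mathcal N$. Faithfulness gives $\Delta(I_\nu)e=0$ and $\Delta(I')(1-e)=0$. Consequently
$$T(Y)=e(Y\otimes F)$$
for every module $Y$ killed by $J(z+\mu)$.

We claim that
$$e\mathcal Ae=\Delta(U(\mathfrak g))\,e.\tag{3.1}$$
Let $s\in e\mathcal Ae$. It kills $\mathcal N$, so $\beta s=\bar s\beta$ for a sheaf endomorphism $\bar s$ of $\mathcal L$. Locally $\bar s=\beta s\iota$, where $\iota$ is an $\mathcal O_X$-linear section of $\beta$. Thus $\bar s$ is a differential operator, and by Step 1 it is the action of some $u\in U(\mathfrak g)$.

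The difference $d=s-\Delta(u)e$ satisfies $\beta d=0$, so its image lies in $\ker e$. Hence $d=ed=0$. This proves (3.1).

**Step 4: submodules.** Let $Y$ be a $(\mathfrak g,K)$-module killed by $J(z+\mu)$, and let $W\subset T(Y)$ be a $(\mathfrak g,K)$-submodule. The subspace $\mathcal AW\subset Y\otimes F$ is stable under $\mathcal A$ and under $K$. It therefore equals $Y'\otimes F$ for a $(\mathfrak g,K)$-submodule $Y'\subset Y$. By (3.1),
$$T(Y')=e\mathcal AW=e\mathcal AeW=W.$$
So every submodule of $T(Y)$ is the translate of a submodule of $Y$.

Taking $Y=Y_i$ gives the first assertion. If $Y_1\not\simeq Y_2$, take $Y=Y_1\oplus Y_2$. The only submodules of $T(Y)$ are then $0$, $T(Y_1)$, $T(Y_2)$ and $T(Y)$. The graph of an isomorphism $T(Y_1)\simeq T(Y_2)\neq0$ would be another. ∎

## 4. Flag varieties satisfying (S)

**Lemma 4.1.** *Let $\mathbf G=\mathrm{Sp}(V_{\mathbb C})$ or $\mathrm{SO}(V_{\mathbb C})$. Let $P$ be the stabilizer of an isotropic flag with successive quotients of dimensions $d_1,\dots,d_h$, in any order. Put $c_0=\dim V-2\sum d_i$. Assume that $c_0=0$ in the symplectic case, and that $c_0\ge\max(1,d_1,\dots,d_h)$ in the orthogonal case. Then (S) holds.*

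*Proof.* Adding orthogonal complements identifies $X$ with the variety of self-dual flags $V_\bullet$ of type
$$\mathbf d=(d_1,\dots,d_h,c_0,d_h,\dots,d_1).$$
In the orthogonal case, $\mathbf G$ is transitive on these flags because $c_0>0$. Then
$$T^*X=\{(V_\bullet,x): x\in\mathfrak g,\ xV_i\subset V_{i-1}\text{ for all }i\},$$
and the moment map is the projection to $x$.

Let $\lambda$ be the partition whose columns have the lengths listed in $\mathbf d$. By hypothesis, **all parts of $\lambda$ are even in the symplectic case, and all are odd in the orthogonal case.** Let $C$ be the nilpotent $\mathrm{GL}(V_{\mathbb C})$-orbit of Jordan type $\lambda$. By the classification of nilpotent orbits, $O=C\cap\mathfrak g$ is nonempty and is a single $\mathbf G$-orbit.

*Birationality.* We recall the classical facts in type A. An endomorphism $x$ satisfies $xV_i\subset V_{i-1}$ for some flag of type $\mathbf d$ if and only if $x\in\overline C$. For $x\in C$ this flag is unique.

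Let $x\in O$. The orthogonal complements of the members of its unique flag form a flag of the same type with the same property. So the flag is self-dual, and the fibre of the moment map over $x$ is one point. The image of the moment map is closed and irreducible. It lies in $\overline C\cap\mathfrak g$, so it contains $O$ as an open subset. Thus $T^*X\to\overline O$ is proper and birational.

*Normality.* We use the criterion of Kraft and Procesi [KP, §3 and Thm. 16.2]. The closure of a symplectic or orthogonal nilpotent class is normal unless it has a minimal degeneration of type (e). Type (e) means that deleting common initial rows and columns from the two partitions leaves the *orthogonal* degeneration
$$(2k,2k)>(2k-1,2k-1,1,1).$$
Each deleted column interchanges the orthogonal and symplectic types.

Deleting a column also changes the parity of every surviving row. Hence every orthogonal partition obtained from $\lambda$ in this way has only odd parts. Type (e) cannot occur, and $\overline O$ is normal.

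By Zariski's main theorem, $\Gamma(T^*X,\mathcal O)=\mathbb C[\overline O]$, which is a quotient of $S(\mathfrak g)$. ∎

## 5. Saturated parameters

**Definition.** A parameter $\psi$ as in (2.1) is *saturated* if $\psi_u\ne0$ and, with $r=b_1$:

* every positive integer $b\le r$ with $b\equiv r\pmod 2$ occurs among the $b_j$;
* if $G$ is orthogonal, then $a_i\le r+1$ for all $i$.

Throughout this section $\psi$ is saturated. Thus consecutive $b_j$ differ by $0$ or $2$, and $b_\ell\in\{1,2\}$.

### 5.1. The parabolic subgroup

Group the $b_j$ as follows. In the odd orthogonal case, first append a term $0$ if $\ell$ is even.

| $G$ | the $b_j$ | set aside | pairs | $c_0$ |
|---|---|---|---|---|
| symplectic | odd, with $\ell$ odd | $b_\ell=1$ | $(b_1,b_2),(b_3,b_4),\dots$ | $0$ |
| odd orthogonal | even | $b_1=r$ | $(b_2,b_3),(b_4,b_5),\dots$ | $r+1$ |
| even orthogonal | odd, with $\ell$ even | $b_1=r$ and $b_\ell=1$ | $(b_2,b_3),(b_4,b_5),\dots$ | $r+1$ |

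To a pair $(b,b')$ attach
$$c=\frac{b+b'}2\le r,\qquad s=\frac{b-b'}4\in\{0,\tfrac12\}.$$
List these as $(c_1,s_1),\dots,(c_f,s_f)$, with $s_1\ge\dots\ge s_f$. The standard representation of $\mathfrak g_0$ has dimension $c_0+2\sum_{j\geq1} c_j$.

Let $\mathfrak p_0=\mathfrak m_0+\mathfrak n_0\subset\mathfrak g_0$ be the standard parabolic subalgebra stabilizing an isotropic flag with steps $c_1,\dots,c_f$. Put
$$z_0=(s_1^{c_1},\dots,s_f^{c_f},0,\dots,0).$$

**Lemma 5.1.** *The infinitesimal character of $\psi_u$ is $z_0+\rho(\mathfrak m_0)$.*

*Proof.* On the factor $\mathfrak{gl}(c)$ attached to $(b,b')$, the entries of $z_0+\rho(\mathfrak m_0)$ decrease in steps of $1$ from
$$s+\frac{c-1}2=\frac{b-1}2\qquad\text{to}\qquad s-\frac{c-1}2=-\frac{b'-1}2 .$$
Together with their negatives, they form the union of the strings $\frac{b-1}2,\dots,-\frac{b-1}2$ and $\frac{b'-1}2,\dots,-\frac{b'-1}2$. These are the strings contributed by $R[b]$ and $R[b']$.

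In the orthogonal cases, the entries of $\rho(\mathfrak{so}(r+1))$ and their negatives form the strings of the terms set aside. In the symplectic case, the term set aside accounts for the zero weight of the standard representation of the dual group. In the even orthogonal case one entry is $0$, so there is no ambiguity of sign. ∎

Now let $P=MN\subset\mathbf G=G(\mathbb C)$ be the standard parabolic subgroup stabilizing an isotropic flag with steps
$$a_1,\dots,a_v,\ c_1,\dots,c_f.$$
By saturation and Lemma 4.1, **$P$ satisfies (S)**. Put
$$z=(t_1^{a_1},\dots,t_v^{a_v},\ s_1^{c_1},\dots,s_f^{c_f},\ 0,\dots,0).$$

We check the hypotheses of §3.

* The weight $z$ is dominant, because $t_v\ge\frac12\ge s_1$.
* By Lemma 5.1, $\nu=z+\rho(\mathfrak m)$ is the infinitesimal character of $\psi$.
* All entries of $\nu$ and of $\rho(\mathfrak g)$ lie in $\delta+\mathbb Z$. Hence $z+\rho(\mathfrak n)=\nu+\rho(\mathfrak g)-2\rho(\mathfrak m)$ has integer entries. It is orthogonal to the roots of $\mathfrak m$, so it is a character of $P$.
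* The weight $\mu$ of (F4) is a dominant character of $P$.

The functor $T$ of §3 is therefore the translation functor of (F4). No compatibility between $P$ and the Cartan involution is required.

### 5.2. One ideal kills the whole packet

**Lemma 5.2.** *Every module $A_{\mathfrak q}(t+\mu,\sigma)$ in (F4) is killed by $J(z+\mu)$.*

*Proof.* Two-sided ideals of $U(\mathfrak g)$ are stable under the connected group $\mathbf G$. Conjugating $(P,z,\mu)$ therefore leaves $J(z+\mu)$ unchanged. So, for the given $\mathfrak q$, we may assume that
$$\mathfrak p=\Bigl(\bigoplus_i\mathfrak{gl}(a_i)\oplus\mathfrak p_0\Bigr)+\mathfrak u\subset\mathfrak q.$$

Put $W_0=\mathrm{pro}_{\mathfrak p_0}^{\mathfrak g_0}(\mathbb C_{z_0+\rho(\mathfrak n_0)})$. By Lemma 5.1, this nonzero module has the same infinitesimal character as $\sigma$. There is exactly one maximal ideal of $U(\mathfrak g_0)$ with a given infinitesimal character [Di, 8.5.8]. By (F5),
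$$\operatorname{Ann}W_0\subset\operatorname{Ann}\sigma.\tag{5.1}$$

Since $U(\mathfrak g)$ is a free left $U(\mathfrak q)$-module, every $\mathfrak q$-module $W$ satisfies
$$\operatorname{Ann}\mathrm{pro}_{\mathfrak q}^{\mathfrak g}(W)=\{u: U(\mathfrak g)u\subset \operatorname{Ann}_{U(\mathfrak q)}(W)\,U(\mathfrak g)\}.$$
Thus $\mathrm{pro}_{\mathfrak q}^{\mathfrak g}$ preserves inclusions of annihilators. Production in stages, with $\rho(\mathfrak n)=\rho(\mathfrak u)+\rho(\mathfrak n_0)$, gives
$$\mathrm{pro}_{\mathfrak q}^{\mathfrak g}(\mathbb C_{t+\mu+\rho(\mathfrak u)}\otimes W_0)=\mathrm{pro}_{\mathfrak p}^{\mathfrak g}(\mathbb C_{z+\mu+\rho(\mathfrak n)}).$$
By (5.1), $J(z+\mu)$ kills $\mathrm{pro}_{\mathfrak q}^{\mathfrak g}(\mathbb C_{t+\mu+\rho(\mathfrak u)}\otimes\sigma)$.

Finally, an $\mathrm{Ad}(K)$-stable ideal that kills a $(\mathfrak g,L\cap K)$-module $W$ also kills its derived Zuckerman modules. These modules are relative Lie algebra cohomology groups with coefficients in the $W$-valued regular functions on $K$. The action of $u\in U(\mathfrak g)$ on them is induced by the pointwise action of the $K$-conjugates of $u$; see [Wa, §6.3]. The lemma now follows from (2.3). ∎

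**Proposition 5.3.** *If $\psi$ is saturated, each module $A_{\mathfrak q}(t,\sigma)$ in (2.2) is irreducible or zero, and the nonzero ones have distinct classes. In particular, $\Pi(\psi)$ is multiplicity free.*

*Proof.* By (F4), these modules are the translates $T(Y)$ of irreducible modules $Y$ with distinct classes. By Lemma 5.2, Proposition 3.1 applies to all these $Y$. This proves the assertion, except that for even orthogonal $G$ we must also consider conjugation by $\mathrm O(V)$.

In that case, let $o\in\mathrm O(V)\smallsetminus G$ normalize $K$. Both $\mu$ and $\nu$ have a zero entry, so $T(Y^o)\simeq T(Y)^o$. An element of determinant $-1$ in $\mathrm O(c_0,\mathbb C)$ normalizes $P$ and fixes its character $z+\mu+\rho(\mathfrak n)$. Hence $J(z+\mu)$ is stable under $\mathrm O(V_{\mathbb C})$, and it also kills each $Y^o$.

If $T(Y_1)\simeq T(Y_2)^o\ne0$, Proposition 3.1 now gives $Y_1\simeq Y_2^o$. Thus $[Y_1]=[Y_2]$. ∎

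## 6. All parameters of good parity

Let $\psi$ be any parameter as in (2.1). Choose an integer $r\geq 1$, at least as large as all $a_i$ and $b_j$, with $\frac{r-1}2\in\delta+\mathbb Z$. Put
$$\vartheta=\bigoplus_{\substack{0<b\le r\\ b\equiv r\ (2)}}1\otimes R[b],\qquad \psi^\sharp=\vartheta\oplus\psi\oplus\vartheta^\vee.$$
Let $G^\sharp$ be the group of the space obtained by adding $\dim\vartheta$ hyperbolic planes to $V$. Then $\psi^\sharp$ is a saturated parameter of good parity for $G^\sharp$. By (F1) and Proposition 5.3,
$$\Pi(\psi^\sharp)=\pi_\vartheta\rtimes\Pi(\psi)$$
is multiplicity free.

All coefficients of $\Pi(\psi)$ are nonnegative. If some $[\pi]$ had coefficient at least $2$, every constituent of the nonzero module $\pi_\vartheta\rtimes\pi$ would occur at least twice in $\Pi(\psi^\sharp)$. So $\Pi(\psi)$ is multiplicity free.

This proves Theorem A for parameters of good parity. Together with (2.2) and Proposition 5.3, it proves Theorem B. ∎

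**Example.** Take $G=\mathrm{Sp}(8,\mathbb R)$ and $\psi=\phi_{1/2}\otimes R[2]\oplus R[5]$. The complex Levi subgroup in (2.2) is $\mathrm{GL}_2\times\mathrm{Sp}_4$. Its Richardson orbit is $(3,3,1,1)$, whose closure is not normal, so (S) fails. Adding two copies of $R[3]\oplus R[1]$ gives a saturated parameter of $\mathrm{Sp}(16,\mathbb R)$. For it, $M=\mathrm{GL}_2\times\mathrm{GL}_4\times\mathrm{GL}_2$ and $z=(\frac12,\dots,\frac12)$. The orbit is $(6,6,2,2)$, whose closure is normal.

## 7. The remaining parameters

In this section the base field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. The complex case is needed only for Theorem D. Over $\mathbb C$, "entries" refers to both components of the infinitesimal character.

**Lemma 7.1.** *Let $\Lambda=-\Lambda$ be a subset of $\mathbb C/\mathbb Z$ containing $\delta$. Let $\tau$ be a nonzero representation of $\mathrm{GL}_k(\mathbb K)$ of finite length, with an infinitesimal character having no entry in $\Lambda$. Then $\tau\rtimes{}$ is injective on the subgroup of $\mathcal R(G_0)$ spanned by the irreducible representations with all entries in $\Lambda$.*

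*Proof.* We use the Langlands classification, in the refined form due to Shelstad. The group $\mathcal R(G_0)$ has a basis of standard modules $S(\varphi_0,\varepsilon)$. Here $\varphi_0$ is a Langlands parameter, viewed as a representation of $W_{\mathbb K}$, and $\varepsilon$ runs over the characters of its component group that belong to $G_0$. The subgroup in the lemma is spanned by those basis elements whose entries lie in $\Lambda$. Likewise, $\tau$ is an integral combination of standard modules $S(\varphi_1)$ with no entry in $\Lambda$.

The entries of an irreducible representation of $W_{\mathbb K}$ lie in one class modulo $\mathbb Z$. That class is $\delta$ if the representation is self-dual of the same type as the dual group. Hence $\varphi=\varphi_1\oplus\varphi_0\oplus\varphi_1^\vee$ has the same component group as $\varphi_0$, and
$$S(\varphi_1)\rtimes S(\varphi_0,\varepsilon)=S(\varphi,\varepsilon)\quad\text{in }\mathcal R(G).$$

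We recover $\varphi_0$ from $\varphi$ as the sum of the constituents with entries in $\Lambda$. So the elements $\tau\rtimes S(\varphi_0,\varepsilon)$ have pairwise disjoint supports in the standard basis. Each is the class of a nonzero representation, so they are linearly independent. ∎

**Proof of Theorem A.** Write $\psi=\vartheta\oplus\psi_0\oplus\vartheta^\vee$ as in (F2), and assume $\Pi(\psi)\ne0$. By §6, $\Pi(\psi_0)$ is multiplicity free. By (F1) and (F2), $\Pi(\psi)$ is the sum of the irreducible representations $\pi_\vartheta\rtimes\pi$ for $\pi$ in $\Pi(\psi_0)$. Their classes are distinct by Lemma 7.1 with $\Lambda=\{\delta\}$. ∎

Localizations of global parameters are not known to be bounded. They do have the form
$$\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee,\qquad\psi_1=\bigoplus_j|\cdot|^{x_j}\vartheta_j,\qquad 0<x_j<\tfrac12,\tag{7.1}$$
with $\psi_0$ bounded and each $\vartheta_j$ bounded and irreducible. Put $\tau_j=\pi_{\vartheta_j}|\det|^{x_j}$. The packet is defined in [Ar, §1.5] by
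$$\Pi(\psi)=(\tau_1\times\tau_2\times\cdots)\rtimes\Pi(\psi_0).$$

**Proposition 7.2.** *Over $\mathbb R$ or $\mathbb C$, the packet of a parameter (7.1) is multiplicity free.*

*Proof.* The packet $\Pi(\psi_0)$ is multiplicity free, by Theorem A over $\mathbb R$ and by [MR5] over $\mathbb C$. The entries of its members lie in
$$\Lambda=\{y\in\mathbb C/\mathbb Z:\operatorname{Re}y\in\tfrac12\mathbb Z\}.$$
The entries of $\tau_j$ lie in a single class $y_j\notin\Lambda$. By Lemma 7.1, it suffices to prove that $(\tau_1\times\tau_2\times\cdots)\rtimes\pi$ is irreducible for each $\pi$ in $\Pi(\psi_0)$.

Replacing $\tau_j$ by its contragredient changes $y_j$ to $-y_j$ and leaves the induced class in $\mathcal R(G)$ unchanged. Since $y_j\ne-y_j$, we can make such replacements so that $y_i+y_j\ne0$ for all $i,j$.

Let $\tau$ be the resulting product. Each factor has the form $u|\det|^{\pm x}$, and is one of the two factors of an irreducible unitary complementary series $u|\det|^x\times u|\det|^{-x}$. Products of irreducible unitary representations of general linear groups are irreducible [V1, Ta]. So $\tau$, being a subproduct of an irreducible product, is irreducible.

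No coroot of the unipotent radical now pairs integrally with the infinitesimal character of $\tau\boxtimes\pi$. Under this condition parabolic induction preserves irreducibility. This is a standard consequence of the reducibility criterion of Speh and Vogan [SV]: the rank-one intertwining operators for those roots are isomorphisms, so $\tau\rtimes\pi$ is both a quotient of a standard module and a submodule of the corresponding costandard module. ∎

**Proof of Corollary C.** By the classification of the unitary dual [V1, Ta], $\tau$ is a product of some $\pi_\vartheta$, with $\vartheta$ bounded, and of complementary series as above. Let $\pi$ belong to $\Pi(\psi)$. Replace each factor $u|\det|^{-x}$ by its contragredient and apply (F1). This shows that $\tau\rtimes\Pi(\psi)$ is the packet of a parameter of the form (7.1). It is multiplicity free by Proposition 7.2, and hence so is $\tau\rtimes\pi$. ∎

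## 8. Proof of Theorem D

**Part 1.** Let $G$ be $\mathrm{Sp}_{2n}$ or split $\mathrm{SO}_{2n+1}$ over a number field. By [Ar, Thm. 1.5.2], the discrete spectrum is a direct sum of spaces $L^2_\psi$ indexed by discrete global parameters. Arthur's integer $m_\psi$ equals $1$ for these groups. So $L^2_\psi$ is isomorphic to a subsum of the restricted tensor product of the local packets $\Pi(\psi_v)$, counted with their multiplicities.

Each $\Pi(\psi_v)$ is multiplicity free. At archimedean places this is Proposition 7.2. At finite places it is Mœglin's theorem [M1], which extends to parameters of the form (7.1) by [M2]. Hence each $L^2_\psi$ is multiplicity free.

The Satake parameters of any constituent of $L^2_\psi$ determine $\psi$, by the theorem of Jacquet and Shalika [JS]. So different spaces $L^2_\psi$ have no common constituent. This proves part 1.

**Parts 2 and 3.** We use stable range theta lifts, as Gan and Ichino do in [GI]. Let $(H,H')$ be one of the pairs
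$$(\mathrm{Mp}_{2n},\ \text{split }\mathrm{SO}_{2N+1}),\qquad(\mathrm O(V),\mathrm{Sp}_{2N})\ \ (\dim V\text{ even}),\qquad(\mathrm O(V),\mathrm{Mp}_{2N})\ \ (\dim V\text{ odd}),$$
with $N$ sufficiently large. Let $\pi$ be an irreducible unitary representation of $H(\mathbb A)$, genuine if $H$ is metaplectic. The product $\theta(\pi)=\bigotimes_v\theta(\pi_v)$ of its local theta lifts is a nonzero irreducible unitary representation of $H'(\mathbb A)$.

A theorem of J.-S. Li [Li] compares the multiplicities in the two discrete spectra (see also [GL, Thm. 2.5] and [Ga, Cor. 8.3]):
$$m_{\rm disc}(\pi)\le m_{\rm disc}(\theta(\pi)).$$

For the first two pairs, the right side is at most $1$ by part 1. This proves part 3 for even $\dim V$. It also proves part 2, since the non-genuine spectrum of $\mathrm{Mp}_{2n}$ is that of $\mathrm{Sp}_{2n}$. For the third pair, the right side is at most $1$ by part 2. This proves part 3 for odd $\dim V$. ∎
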